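\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\calo}{\mathcal O}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Gr}{\operatorname{Gr}}

\begin{document}

\begin{center}
{\Large\bf K\"ahler fibrations without semistable reduction}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
By a theorem of Abramovich and Karu, a fibration of complex projective
varieties becomes weakly semistable after an alteration of the base and a
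modification of the total space. We show that this is false for compact
K\"ahler manifolds, even for projective morphisms and even in codimension
one. The counterexample is a family of three-dimensional quadrics over a
threefold ruled over a non-algebraic K3 surface.
\end{abstract}

\tableofcontents

\section{Introduction}

Many arguments about families of algebraic varieties begin by making the
family semistable. Over a curve this is possible by the theorem of Kempf,
Knudsen, Mumford and Saint-Donat \cite{KKMS}: after a finite base change
and a modification, all fibers become reduced divisors with normal
crossings. Over a projective base of higher dimension, Kawamata's covering
trick gives the same conclusion in codimension one. This is one of the
ingredients in the work of Kawamata and Viehweg on positivity of direct
images \cite{Ka,Vi}.

Abramovich and Karu \cite{AK} went beyond codimension one. They proved that
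every fibration of complex projective varieties can be made weakly
semistable, that is, toroidal and flat, with reduced fibers and smooth base.
Adiprasito, Liu and Temkin \cite{ALT} showed that the total space can be
made smooth as well.

One would like to have the same tool for compact K\"ahler manifolds. There
are analytic results in this direction. The functorial methods of
Abramovich, Temkin and W\l odarczyk \cite{ATW} apply to complex spaces, with
stack-theoretic modifications allowed, and Enokizono and Hashizume \cite{EH}
work with spaces which are projective over a Stein base. As far as we know,
the question remained open for honest alterations of a compact K\"ahler base.

It is clear where the usual proof breaks down: a non-algebraic manifold may
have no ramified coverings. This alone does not give a counterexample,
because one is free to change the total space bimeromorphically, and a
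degeneration which seems to require a base change may disappear on another
model (see Remark \ref{rem:trivial}). One has to control all models at once.

In this note we answer the question in the negative. We construct a flat
projective morphism $f:X\to B$ of simply connected compact K\"ahler
manifolds, with $\dim X=6$ and $\dim B=3$, which cannot be made weakly
semistable, even in codimension one, by any alteration of $B$ and any
bimeromorphic change of the total space (Theorem \ref{thm:main}). The new
spaces are not required to be K\"ahler or smooth. The singularities of $f$
are as simple as they could be: its fibers are quadrics with at most one
node. Taking products, we get fibrations without weak semistable reduction
whenever the base and the fibers are allowed to have dimension at least three.

The argument goes as follows. We take a K3 surface $S$ whose Picard group is
generated by a class of square $-10$, and a suitable stable bundle $E$ of rank
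two on it. Both $X$ and $B$ are fiber bundles over $S$ associated with
$E\oplus T_S$, with structure group $G=GL_2\times SL_2$. They have so few
subvarieties that every alteration of $B$ is bimeromorphic, and that $G$ acts
on the general fiber over $S$ of every model of $X$. Thus the problem becomes
an equivariant one. Looking at the limit of the center of $G$, we find that
each model either has a multiple component over the discriminant, or has a
point with a vanishing three-sphere. The latter cannot happen for a toroidal
morphism.

That fibrations of K\"ahler manifolds with few meromorphic functions have
almost homogeneous fibers was discovered by Fujiki \cite{Fuj}; see \cite{Ca}
for a recent account. Our description of subvarieties extends the one known
for the projectivized tangent bundle of a hyperk\"ahler manifold with trivial
Picard group, due to Campana and Toma (see \cite{Ca} and the appendices to
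\cite{MP}). Its proof is the standard relation between subsheaves and
holonomy, as in \cite{BK}. In the language of \cite{JJP}, the group $G$ plays
the role of a Galois group.

Our method says nothing about bases of dimension two. It also leaves open
whether one can always obtain a flat family with reduced fibers when the
toroidal condition is dropped.

\section{Semistable fibrations}

We first fix the terminology, following \cite{AK}. All complex spaces are
reduced and Hausdorff, and toric varieties are normal.

\subsection{Alterations and models}

\begin{definition}
A {\bf fibration} is a surjective holomorphic map with connected fibers
between irreducible normal compact complex spaces. An {\bf alteration} is a
surjective generically finite holomorphic map between such spaces.
\end{definition}

\begin{definition}
Let $f:X\to B$ be a fibration and $B'\to B$ an alteration. A {\bf model} of
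$f$ over $B'$ is a fibration $X'\to B'$ which is bimeromorphic over $B'$ to
the component of $X\times_BB'$ dominating $B'$.
\end{definition}

\begin{definition}
A fibration $X\to B$ is {\bf weakly semistable} if it is flat with reduced
fibers, $B$ is smooth, and for some choice of boundary divisors on $X$ and
$B$ it is locally isomorphic to a dominant toric morphism of toric varieties
with their toric boundaries. Horizontal boundary components are allowed.
A {\bf weak semistable reduction} of $f$ is a weakly semistable model
$X'\to B'$ for which the map $X'\dashrightarrow X$ is holomorphic.
\end{definition}

\subsection{Toroidal pairs}

We shall use only a small part of this structure.

\begin{definition}
Let $Z$ be a hypersurface in a complex space $X$. The pair $(X,Z)$ is
{\bf toroidal} at $q\in Z$ if its germ at $q$ is isomorphic to a germ of a
pair $(V,\{\chi=0\})$, where $V$ is an affine toric variety and $\chi$ is a
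character regular on $V$. Multiplicities are ignored here.
\end{definition}

\begin{definition}\label{def:codim1}
A fibration $f:X\to B$ is {\bf weakly semistable in codimension one} if
every prime divisor $D\subset B$ has a dense Zariski open subset $D^\circ$,
contained in the smooth locus of $B$, such that at all points of
$f^{-1}(D^\circ)$ the divisor $f^*D$ is reduced and the pair
$(X,f^{-1}(D))$ is toroidal.
\end{definition}

\begin{remark}
A weakly semistable fibration has this property. The divisor $f^*D$ is
reduced because $f$ is flat with reduced fibers. If $D$ is a boundary
component, then near its general point it is given by a character, which
pulls back to a character. If it is not, then near any point over a general
point of $D$ the map $f$ is the projection of a product of a toric germ with
a germ of $B$, and $f^{-1}(D)$ is given by a coordinate on the second factor.
\end{remark}

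The following well-known property is the obstruction we are going to use.

\begin{lemma}\label{lem:aspherical}
If $(X,Z)$ is toroidal at $q$, then $q$ has arbitrarily small neighbourhoods
$\Omega$ such that every continuous map $S^3\to\Omega\setminus Z$ is
null-homotopic.
\end{lemma}

\begin{proof}
Passing to an invariant affine open subset of $V$, we may assume that $q$
lies in the closed orbit. Then $V=V_1\times(\C^*)^k$ and
$Z=Z_1\times(\C^*)^k$, and $q$ projects to the fixed point $o\in V_1$. It is
enough to treat $(V_1,Z_1)$ at $o$.

Choose nontrivial characters $\chi_i$ generating the coordinate ring of
$V_1$, and a one-parameter subgroup $\gamma$ on which all $\chi_i$ have
positive weight. The neighbourhood $\Omega=\{|\chi_i|<\varepsilon\}$ is
preserved by $\gamma(r)$ for $0<r\leq1$. The complement $V_1\setminus Z_1$
is an affine toric variety, so it has the homotopy type of a compact torus
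\cite[\S3.2]{Ful}. Hence any map $S^3\to\Omega\setminus Z_1$ extends to a map
of the four-ball to $V_1\setminus Z_1$. For small $r$, the element
$\gamma(r)$ moves this ball into $\Omega\setminus Z_1$, and the sphere stays
in $\Omega\setminus Z_1$ as $r$ decreases from $1$.
\end{proof}

\section{Non-algebraic K3 surfaces and stable bundles}

\subsection{A surface without curves}

For the facts about K3 surfaces used here see \cite[Chapter VIII]{BHPV}.
By surjectivity of the period map, there is a K3 surface $S$ with
\[
\Pic(S)=\Z L,\qquad L^2=-10.
\]
We fix it for the rest of the paper. An irreducible curve on a K3 surface has
a nonzero class of square at least $-2$. Therefore $S$ has no curves, and
{\bf every proper analytic subset of $S$ is finite}.

Since there are no $(-2)$-classes in $\Pic(S)$, the K\"ahler cone of $S$ is
the whole positive cone. The orthogonal complement of $L$ in
$H^{1,1}(S,\R)$ has signature $(1,18)$, so it contains a K\"ahler class
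$\omega$. With respect to $\omega$, {\bf every coherent sheaf on $S$ has
degree zero}. We equip $S$ with the Ricci-flat K\"ahler metric in this class.
Its holonomy group is $SU(2)$.

\subsection{Hermite--Einstein bundles}

We need the following part of the solution by Teleman and Toma of the
existence problem for rank two bundles.

\begin{theorem}[\cite{TT}]
On a non-algebraic K3 surface, a topological complex vector bundle of rank
two with $c_1$ of type $(1,1)$ and $4c_2-c_1^2=6$ admits a holomorphic
structure.
\end{theorem}

Thus there is a holomorphic bundle $E$ of rank two on $S$ with
\[
\det E=L,\qquad c_2(E)=-1.
\]

\begin{lemma}\label{lem:irreducible}
The bundle $E$ has no subsheaves of rank one. In particular, it is stable.
\end{lemma}

\begin{proof}
A saturated subsheaf of rank one is a line bundle $L^k$, with quotient
$L^{1-k}\otimes I_Z$ for a finite subscheme $Z$. This would give
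$c_2(E)=10k(k-1)+\operatorname{length}(Z)\geq0$.
\end{proof}

\begin{theorem}[\cite{UY}; {\cite[\S V.8]{Ko}}]\label{thm:HE}
A stable holomorphic bundle on a compact K\"ahler manifold has a
Hermite--Einstein metric. If $F$ is any bundle with a Hermite--Einstein
metric, then a saturated subsheaf of $F$ having the same slope as $F$ is a
subbundle preserved by the Chern connection.
\end{theorem}

\subsection{Associated bundles}

Put $G=GL_2(\C)\times SL_2(\C)$, and fix a holomorphic symplectic form on
$S$. Let $P\to S$ be the holomorphic principal $G$-bundle of pairs consisting
of a frame of $E$ and a symplectic frame of $T_S$.

\begin{definition}
For a variety or a vector space $Y$ with an action of $G$, we denote by
$Y_S=P\times^GY$ the {\bf associated bundle} over $S$. An invariant ideal
$J\subset\calo_Y$ defines an ideal $J_S\subset\calo_{Y_S}$. By a
{\bf projective $G$-variety} we mean a closed invariant subvariety in the
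projectivization of a representation of $G$.
\end{definition}

If $Y$ is a smooth projective $G$-variety, then $Y_S$ is a submanifold of the
projectivization of a vector bundle on $S$. Hence it is a compact K\"ahler
manifold.

\section{Modifications and group actions}

Two general results allow us to deal with models which are not projective
over the base. The first is Hironaka's analytic version of the Chow lemma.

\begin{theorem}[\cite{Hi}]\label{thm:chow}
Let $\varphi:X\dashrightarrow X'$ be a bimeromorphic map from a compact
complex manifold to a compact complex space. Then there is a nonzero coherent
ideal $I\subset\calo_X$ such that $\varphi$ becomes holomorphic on the
blow-up of $I$.
\end{theorem}

The second is Blanchard's lemma.

\begin{theorem}[{\cite[\S2.4]{Akh}}]\label{thm:blanchard}
Let a connected complex Lie group act holomorphically on a complex space $Y$,
and let $\mu:Y\to W$ be a proper holomorphic map with
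$\mu_*\calo_Y=\calo_W$. Then the group acts holomorphically on $W$ in such a
way that $\mu$ is equivariant.
\end{theorem}

\begin{corollary}\label{cor:finite}
A holomorphic map from a smooth three-dimensional quadric to a complex space
is finite as soon as its image has dimension three.
\end{corollary}

\begin{proof}
The first map in the Stein factorization is equivariant for the transitive
action of $SO_5(\C)$. So all its fibers have the same dimension, which is
zero.
\end{proof}

\section{A pencil of quadrics without semistable reduction}

Let $M_2$ be the space of $2\times2$ matrices, and consider the smooth
four-dimensional quadric
\[
Q=\{[A:t:u]\ |\ \det A=tu\}\subset\PP(M_2\oplus\C\oplus\C).
\]
The group $G$ acts on it by
\[
(g,h)\cdot[A:t:u]=[gAh^{-1}:\det(g)\,t:u].
\]
The base locus of the pencil $[t:u]$ is the smooth quadric surface
$\PP^1\times\PP^1$ of matrices of rank one. Let $Y$ be the blow-up of $Q$
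along this surface, $H\subset Y$ the exceptional divisor, and
\[
\tau=t/u:\ Y\longrightarrow\PP^1
\]
the resulting morphism. It is equivariant, with $(g,h)$ acting on $\PP^1$ as
multiplication by $\det g$. Its fibers are three-dimensional quadrics, which
are smooth over $\C^*$ and have one node over $0$ and over $\infty$.

The open set $Y^*=\tau^{-1}(\C^*)$ consists of two orbits. The open one is
\[
\{[A:\det A:1]\ |\ \det A\neq0\}\cong GL_2(\C),
\]
and on it $\tau=\det$. The closed one is the divisor
$H^*=H\cap Y^*\cong\PP^1\times\PP^1\times\C^*$.

Now set
\[
X=Y_S,\qquad B=(\PP^1)_S=\PP(L\oplus\calo_S),
\]
and let $f:X\to B$ be induced by $\tau$. In other words, $X$ is the blow-up
of the Grassmann bundle $\Gr(2,E\oplus T_S)$ along
$\PP(E)\times_S\PP(T_S)$. The manifolds $X$ and $B$ are compact, K\"ahler and
simply connected, of dimensions $6$ and $3$. The morphism $f$ is flat and
projective. It is smooth outside of the two sections $D$ and $D_\infty$ of
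$B\to S$ which correspond to $0$ and $\infty$.

\begin{theorem}\label{thm:main}
There is no alteration $B'\to B$ over which $f$ has a model that is weakly
semistable in codimension one. In particular, $f$ has no weak semistable
reduction.
\end{theorem}

We deduce this from two more precise statements, one about the base and one
about the total space.

\begin{proposition}\label{prop:base}
Every alteration $B'\to B$ is an isomorphism over the complement of a finite
subset of $S$.
\end{proposition}

\begin{theorem}\label{thm:models}
Let $f':X'\to B$ be a model of $f$. Suppose that the components of $f'^*D$
which dominate $D$ have multiplicity one. Then for all but finitely many
$b\in D$ the fiber $f'^{-1}(b)$ contains a point at which the pair
$(X',f'^{-1}(D))$ is not toroidal.
\end{theorem}

Indeed, let $X'\to B'$ be a model of $f$. By Proposition \ref{prop:base},
the composition $X'\to B$ is a model too. Theorem \ref{thm:models} then shows
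that the condition of Definition \ref{def:codim1} fails for the strict
transform of $D$ in $B'$. This gives Theorem \ref{thm:main}.

\begin{remark}
Each of the two requirements can be met separately. The fibers of $f$ itself
are reduced. If we blow up the locus of nodes, the preimage of $D$ acquires
normal crossings, but the exceptional divisor has multiplicity two.
\end{remark}

\begin{remark}\label{rem:trivial}
Suppose that $T_S$ is replaced by $\calo_S^2$ in the construction. The base
and the local structure of $f$ do not change. The open part of the total
space now consists of pairs of vectors $e_1,e_2\in E$ with
$e_1\wedge e_2=t\in L$, $t\neq0$. The substitution
$e_2'=e_2/t\in E\otimes L^{-1}$ turns this equation into $e_1\wedge e_2'=1$,
so this fibration has a smooth model. For the same reason $f$ has smooth
models locally over $S$. The obstruction in Theorem \ref{thm:models} is
therefore a global one.
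\end{remark}

Both proofs rest on the following description of analytic subspaces, which is
established in the next section.

\begin{theorem}\label{thm:ideals}
Let $Z$ be a projective $G$-variety and $I\subset\calo_{Z_S}$ a coherent
ideal. Then there is a $G$-invariant ideal $J\subset\calo_Z$ such that
$I=J_S$ over the complement of a finite subset of $S$.
\end{theorem}

\begin{proof}[Proof of Proposition \ref{prop:base}]
The only proper invariant closed subsets of $\PP^1$ are the subsets of
$\{0,\infty\}$. By Theorem \ref{thm:ideals}, every proper analytic subset of
$B$ is contained in the union of $D$, $D_\infty$ and finitely many fibers of
$B\to S$.

The complement $B\setminus(D\cup D_\infty)$ is the $\C^*$-bundle $L^\times$
of nonzero vectors of $L$. In the exact sequence
\[
\pi_2(S)=H_2(S,\Z)\longrightarrow\pi_1(\C^*)\longrightarrow
\pi_1(L^\times)\longrightarrow1
\]
the first map is, up to sign, the pairing with $c_1(L)$. It is surjective
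because $c_1(L)$ is primitive in $H^2(S,\Z)$. Hence $L^\times$ is simply
connected. It stays so after removing finitely many fibers, which have
codimension two.

An alteration is a connected unramified covering outside of a proper analytic
subset of $B$, so it has degree one. By Zariski's main theorem, it is then an
isomorphism outside of an analytic subset of $B$ of dimension at most one.
The image of this subset in $S$ is finite.
\end{proof}

We turn to the equivariant problem. Let $\tilde Y\to Y$ be the blow-up of a
nonzero invariant ideal $J$. Over $Y^*$ we can write
$J=\calo(-kH^*)\cdot J_1$, where the zero set of $J_1$ is invariant and has
codimension at least two. This zero set is empty, as there are no such orbits
in $Y^*$. Thus $\tilde Y\to Y$ is an isomorphism over $Y^*$.

\begin{proposition}\label{prop:equivariant}
Let $W$ be a compact complex space with a holomorphic action of $G$, and let
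$\tilde Y\to W\xrightarrow{\ \tau\ }\PP^1$ be an equivariant factorization of
the pencil, where the first map is surjective and is an isomorphism over
$\C^*$. Suppose that $W$ is smooth and $\tau$ is a submersion at all points
of a dense subset of $W_0=\tau^{-1}(0)$. Then the point
\[
p=\lim_{\lambda\to0}\lambda\Id\in W_0,\qquad
\text{where }\lambda\Id\in GL_2(\C)\subset W,
\]
is fixed by $G$ and does not lie in the closure of $H^*$.
\end{proposition}

\begin{proof}
The limit exists in the projective variety $\tilde Y$, and hence in $W$. It
is fixed by the central subgroup $\{(\lambda\Id,\Id)\}$. It is also fixed by
the diagonal subgroup of $G'=SL_2\times SL_2$, since this subgroup fixes each
$\lambda\Id$. The diagonal is a maximal subalgebra of
$\mathfrak{sl}_2\oplus\mathfrak{sl}_2$. So either $p$ is fixed by $G$, or its
orbit $O=G'p$ has dimension three.

Suppose the latter. The set $W_0$ has pure dimension three. Its singular
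locus, for the reduced structure, is invariant and of smaller dimension, so
it does not meet $O$. Therefore $O$ is open in $W_0$. The set of points where
$W$ is smooth and $\tau$ is a submersion is invariant and meets $O$, so it
contains $p$.

Consider the central involution $\iota=(-\Id,\Id)\in G$. It fixes $p$, hence
every point of $O$, and it preserves the function $\tau$. Its differential at
$p$ is thus the identity both on the hyperplane $T_pO=\ker d\tau$ and on the
quotient of $T_pW$ by this hyperplane. Having finite order, the differential
is the identity. An automorphism of finite order is linearizable at a fixed
point, so $\iota$ acts trivially near $p$. This is absurd, because $\iota$
acts as $A\mapsto-A$ on the dense subset $GL_2(\C)$. We have shown that $p$
is fixed by $G$.

Let $\Omega_0$ be a neighbourhood of $p$ which embeds in some $\C^N$. Since
the compact group $K=SU(2)\times SU(2)$ fixes $p$, there is a smaller
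neighbourhood $\Omega_1$ with $K\Omega_1\subset\Omega_0$. The $K$-orbit of
any point of $H^*$ is a compact complex surface
$\PP^1\times\PP^1\times\{c\}$, and such a surface cannot lie in $\Omega_0$.
Hence $\Omega_1\cap H^*=\emptyset$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:models}]
{\bf Step 1: the part over $L^\times$.} By Theorem \ref{thm:chow}, there is a
blow-up $\tilde X\to X$ with a bimeromorphic morphism $\mu:\tilde X\to X'$
over $B$. The fibers of $\mu$ are connected since $X'$ is normal. By Theorem
\ref{thm:ideals}, over the complement $S^\circ$ of a finite set we have
$\tilde X=\tilde Y_S$, where $\tilde Y$ is the blow-up of a nonzero invariant
ideal on $Y$.

Let $U\subset B$ be the part of $L^\times$ lying over $S^\circ$. Over $U$ we
have $\tilde X=X$. For $b\in U$, the morphism $\mu$ maps the smooth quadric
$f^{-1}(b)$ onto $f'^{-1}(b)$, which has dimension at least three. By
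Corollary \ref{cor:finite}, $\mu$ is finite over $U$. As it is bimeromorphic
and $X'$ is normal, it is an isomorphism over $U$.

{\bf Step 2: the choice of a fiber.} Let $N\subset f'^{-1}(D)$ be the
analytic set of points at which $X'$ is singular or $f'$ is not a submersion.
Take a component of $f'^{-1}(D)$ dominating $D$. At its general point $X'$ is
smooth, the equation of $D$ pulls back to a coordinate, and the component is
submersive over $D$. So this component is not contained in $N$.

It follows that the components of $N$ which dominate $D\cong S$ have
dimension at most four. Removing finitely many further points from
$S^\circ$, we may assume that $\dim N\cap f'^{-1}(b)\leq2$ for all $b\in D$
over $S^\circ$. Then $N\cap f'^{-1}(b)$ is nowhere dense in $f'^{-1}(b)$.

Fix such a point $b$, and let $s\in S^\circ$ be its image. Trivialize $P$
over a ball $\Delta\subset S^\circ$ around $s$. This identifies $\tilde X_s$
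with $\tilde Y$.

{\bf Step 3: the group action.} Let
\[
\tilde Y\longrightarrow W\xrightarrow{\ \nu\ }X'_s
\]
be the Stein factorization of the restriction of $\mu$ to $\tilde X_s$. The
finite map $\nu$ is bijective, because $\mu$ has connected fibers. It is
therefore a homeomorphism, and an isomorphism over the smooth locus of
$X'_s$.

By Theorem \ref{thm:blanchard}, the action of $G$ descends to $W$. By Step 1,
$\tilde Y\to W$ is an isomorphism over $\C^*$. By Step 2, at the points of a
dense subset of $f'^{-1}(b)$ the space $X'_s$ is smooth and submersive over
$B_s=\PP^1$; the same then holds for $W$. Proposition
\ref{prop:equivariant} applies and gives a fixed point $p\in W_0$. Put
$q=\nu(p)\in f'^{-1}(b)$.

{\bf Step 4: the vanishing sphere.} Let $\tilde H$ be the closure of $H^*$ in
$\tilde Y$. The set $H'=\mu(\Delta\times\tilde H)$ is closed in the part of
$X'$ over $\Delta$. Its fiber over $s$ is the image under $\nu$ of the
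closure of $H^*$ in $W$. Hence $q\notin H'$.

Let $\Omega$ be any neighbourhood of $q$ in $X'$ which lies over $\Delta$ and
is disjoint from $H'$ and from $f'^{-1}(D_\infty)$. By Step 1,
\[
\Omega\setminus f'^{-1}(D)\ \subset\ \Delta\times GL_2(\C).
\]
The orbit of $\lambda\Id$ under $K=SU(2)\times SU(2)$ is the three-sphere
$\lambda\cdot SU(2)$. Since $K$ is compact and fixes $p$, these spheres
converge uniformly to $p$ as $\lambda\to0$. For small $\lambda\neq0$ the
sphere $\{s\}\times\lambda\cdot SU(2)$ thus lies in
$\Omega\setminus f'^{-1}(D)$. It generates
$\pi_3(\Delta\times GL_2(\C))=\Z$, so it is not null-homotopic in
$\Omega\setminus f'^{-1}(D)$. By Lemma \ref{lem:aspherical}, the pair
$(X',f'^{-1}(D))$ is not toroidal at $q$.
\end{proof}

Examples of higher dimension are now obtained by slicing.

\begin{corollary}
For all $m\geq3$ and $k\geq3$, there is a flat projective fibration of simply
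connected compact K\"ahler manifolds, with base of dimension $m$ and fibers
of dimension $k$, which has no weak semistable reduction.
\end{corollary}

\begin{proof}
Put $T_1=\PP^{m-3}$, $T_2=\PP^{k-3}$ and $T=T_1\times T_2$. Suppose that
$X\times T\to B\times T_1$ has a weak semistable reduction $g:X'\to B'$. Let
$D'\subset B'$ be a prime divisor dominating $D\times T_1$. Choose
$D'^\circ\subset D'$ as in Definition \ref{def:codim1}, and shrink it so that
it is \'etale over $D\times T_1$. Cover $g^{-1}(D'^\circ)$ by countably many
toric charts for the pair $(X',g^{-1}(D'))$.

By Sard's theorem, almost every $\theta=(\theta_1,\theta_2)\in T$ is a
regular value of the restriction of $X'\to T$ to every orbit in every chart.
Near a point of the fiber $X'_\theta$, write the chart as a product of a
transversal toric germ with a germ of the orbit. The coordinates of $T$ can
then be taken as a part of the coordinates along the orbit. This shows that
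over $D'^\circ$ the restriction of $g^*D'$ to $X'_\theta$ is reduced and
forms a toroidal pair with $X'_\theta$.

For general $\theta$, a component $B''$ of $B'_{\theta_1}$ which meets
$D'^\circ$ is an alteration of $B$. By Proposition \ref{prop:base} it is
bimeromorphic to $B$, and $D'^\circ\cap B''$ contains a dense open subset of
the strict transform of $D$. The normalization of the component of
$X'_\theta$ dominating $B''$ is then a model of $f$ which contradicts Theorem
\ref{thm:models}.
\end{proof}

\section{Holonomy computations}

It remains to prove Theorem \ref{thm:ideals}. By Lemma
\ref{lem:irreducible} and Theorem \ref{thm:HE}, the bundle $E$ has a
Hermite--Einstein metric. Its Einstein constant is zero, since
$L\cdot\omega=0$. Together with the Ricci-flat metric on $T_S$, it gives a
reduction of $P$ to $U(2)\times SU(2)$, and a connection on $P$ whose
curvature has zero trace with respect to the K\"ahler form.

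\begin{proposition}\label{prop:holonomy}
The holonomy group of this connection is Zariski dense in $G$.
\end{proposition}

\begin{proof}
Let $G_1$ be its Zariski closure. It is reductive, being the closure of a
subgroup of $U(2)\times SU(2)$. It is connected, since $S$ is simply
connected.

The group $G_1$ acts irreducibly on the fiber of $E$ by Lemma
\ref{lem:irreducible}, and on the fiber of $T_S$ because the metric has
holonomy $SU(2)$. A connected reductive subgroup of $GL_2$ which acts
irreducibly contains $SL_2$. Therefore the derived algebra $\mathfrak g_1'$
of the Lie algebra of $G_1$ surjects onto both summands of
$\mathfrak{sl}_2\oplus\mathfrak{sl}_2$. So it is either the whole sum or the
graph of an isomorphism between the summands.

In the second case the isomorphism commutes with $G_1$, as $G_1$ normalizes
$\mathfrak g_1'$. It gives a parallel isomorphism $\End_0E\cong\End_0T_S$
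between the bundles of traceless endomorphisms. This is impossible, because
\[
c_2(\End_0E)=4c_2(E)-L^2=6,\qquad c_2(\End_0T_S)=4\cdot24=96.
\]
Thus $G_1\supset SL_2\times SL_2$.

Finally, the character $(g,h)\mapsto\det g$ is nontrivial on $G_1$, since
$L$ is nontrivial. As $G_1$ is connected, this character maps it onto $\C^*$.
Hence $G_1=G$.
\end{proof}

\begin{corollary}\label{cor:subsheaves}
Let $V$ be a finite-dimensional algebraic representation of $G$. Every
saturated coherent subsheaf of $V_S$ is equal to $V'_S$ for a
subrepresentation $V'\subset V$.
\end{corollary}

\begin{proof}
A Hermitian form on $V$ invariant under $U(2)\times SU(2)$ defines a
Hermite--Einstein metric on $V_S$. All sheaves on $S$ have degree zero, so by
Theorem \ref{thm:HE} a nonzero saturated subsheaf is a parallel subbundle. It
corresponds to a subspace $V'\subset V$ invariant under the holonomy group.
By Proposition \ref{prop:holonomy}, $V'$ is invariant under $G$.
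\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ideals}]
Let $\rho:Z_S\to S$ be the projection, and let $\calo(1)$ be the relatively
very ample line bundle given by the equivariant embedding of $Z$. Since $S$
is compact, there is $k$ such that $\rho^*\rho_*I(k)\to I(k)$ is surjective.
The sheaf $\rho_*I(k)$ is a coherent subsheaf of $\rho_*\calo(k)=V_S$, where
$V=H^0(Z,\calo(k))$.

By Corollary \ref{cor:subsheaves}, the saturation of $\rho_*I(k)$ is $V'_S$
for some subrepresentation $V'\subset V$. The two sheaves coincide outside of
a proper analytic subset of $S$, that is, outside of a finite set. Let
$J\subset\calo_Z$ be the base ideal of the linear system $V'$. It is
invariant, and $I=J_S$ over the complement of this finite set.
\end{proof}

\end{document}
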